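\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathbb{A}}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Zlp{\mathbb{Z}_{(p)}}
\newcommand\bL{\mathbf{L}}
\newcommand\bV{\mathbf{V}}
\newcommand\bk{\mathbf{k}}
\newcommand\X{\mathcal{X}}
\newcommand\M{\mathcal{M}}
\newcommand\cS{\mathcal{S}}
\newcommand\cE{\mathcal{E}}
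\newcommand\cA{\mathcal{A}}

\begin{document}
\title{Intersections of special cycles and the full arithmetic Siegel-Weil formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The aim of this paper is to identify the entire central derivative of an incoherent Siegel-Eisenstein series, including its singular and indefinite Fourier coefficients, with a generating series of arithmetic intersection numbers. We do this for Hilbert-Blumenthal surfaces and, more generally, for every rational quadratic space of signature $(n,2)$ with $n\geq1$. Such an identity was conjectured by Kudla.

The conjecture (\cite{Ku1}, \cite{Ku3}) has one term for each symmetric matrix $T$ of size $n+1$. For Hirzebruch-Zagier cycles ($n=2$), positive definite $T$ and an odd inert prime of good reduction, it is the main theorem of Terstiege \cite{T}, which follows \cite{GK} and \cite{KR}. Li and Zhang \cite{LZ} extended that theorem to all $n$; see \cite{Li} for totally real fields and \cite{HZ} for a case of bad reduction. The archimedean part is known for nonsingular $T$ (\cite{BY2}, \cite{GS}), and for all $T$ on compact varieties \cite{GS}. Heights which enter the singular terms were computed in \cite{BBK} and, up to logarithms of bad primes, in \cite{Ho}; unitary analogues are in \cite{BH} and \cite{C}. The complete identity is known for Shimura curves \cite{KRY}, for modular curves (see \cite{Z}), and by recent work of Chen and Zhu \cite{CZ} for the product of two modular curves. The last is the only orthogonal case of dimension greater than one that we know of in the literature. For $n\geq3$ our varieties are never compact.

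\medskip
Here is the precise statement. Let $L$ be any even lattice of signature $(n,2)$, and put $V=L_\Q$, $g=n+1$ and $k=n/2+1$. Choose a primitive embedding of $L$ into an even unimodular lattice $\bL$ of signature $(N,2)$ with $N\geq10$ (see \cite{N}), and let $\Lambda=L^\perp$. Let $\X$ be the smooth model over $\Z$ of the $\GSpin$ Shimura variety of $\bL$. Its tautological line bundle $\omega$ carries the metric
\[
\|z\|^2=-[z,\bar z]/(4\pi e^{\gamma}),
\]
where $\gamma$ is Euler's constant. We write $\Omega$ for the Chern form and $\deg$ for the volume with respect to $\Omega$. A positive definite lattice $P$ of rank at most $N+1$ defines a special cycle $Z(P)\to\X$ and a class $[Z(P)]$ of codimension $\operatorname{rk}P$. Let $\deg(P)$ be the volume of its generic fibre and $\Ht(P)$ its height with respect to $\omega$ (sections 1 and 2).

The lattice $\bL$ identifies $L^\vee/L$ with $\Lambda^\vee/\Lambda$. An isotropic subgroup $J$ of this group gives even overlattices $L_J$ and $\Lambda_J$. Let $m$ be the M\"obius function, so that $m(0)=1$ and $\sum_{J\subset I}m(J)=0$ for $I\neq0$. Put
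\[
[\M]=\sum_Jm(J)\,[Z(\Lambda_J)].
\]
The generic fibre of this cycle is the Shimura variety $M$ of $L$. Over the primes where $L$ is maximal, $[\M]$ is the image of the fundamental class of the usual integral model \cite{AGHM}, see Corollary \ref{max}. At the other primes we take it as a definition. It imitates the difference divisors of \cite{T}, which were used for $X_0(N)$ in \cite{Z}.

Let $\tau=u+iv$ lie in the Siegel half space of genus $g$, and let $\mu\in(L^\vee/L)^g$, with representative $\tilde\mu\in(\Lambda^\vee)^g$. Suppose that $T\in\Sym_g(\Q)$ is positive semidefinite of corank $e$. Take a tuple $y$ with matrix $T$ in a positive definite space orthogonal to $\Lambda$, and set
\[
P_J=\Lambda_J+\sum_i\Z(\tilde\mu_i+y_i),\qquad C_J=\{c\in\Z^g;\ Tc=0,\ \mu c\in J\}.
\]
Then $Z(P_J)$ is the part with fundamental matrix $T$ of an intersection of $g$ special divisors with $Z(\Lambda_J)$. The excess bundle is $\omega^{-1}\otimes C_J^*$. We metrize $C_J$ by $v^{-1}$ and take the height of the arithmetic Euler class:
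\[
\chi_T(v,\mu)=(-1)^e\sum_Jm(J)\big(\Ht(P_J)-\deg(P_J)\log\covol(C_J)\big).
\]
For all other $T$ we put $\chi_T(v,\mu)=0$. If $L$ is maximal, only $J=0$ occurs. If $T>0$, then $\chi_T$ is the sum over $p$ of $\log p$ times the intersection multiplicity in characteristic $p$.

The archimedean term is built from the form of Garcia and Sankaran \cite{GS}. For $x\in V_\R$ let $R=R(x,z)=2|[x,z]|^2/|[z,\bar z]|$. Let $\varphi_{KM}(x)=e^{-2\pi R}(iR^{-1}\partial R\wedge\bar\partial R-\Omega)$ be the Kudla-Millson form; it is smooth, and $\varphi_{KM}(0)=-\Omega$. Let $\varphi_\mu$ be the characteristic function of $\mu+\hat L^g$. At the point $(z,h)$ of $M(\C)$ put
\[
\nu(x)=\sum_{i=1}^ge^{-2\pi R(x_i,z)}\bigwedge_{j\neq i}\varphi_{KM}(x_j),\qquad
\nu(T,v,\mu)=\sum_{x\in V^g,\ Q(x)=T}\varphi_\mu(h^{-1}x)\,\nu(xv^{1/2}).
\]
As in \cite{CZ}, the integral of the Green current is regularized by a Mellin transform:
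\[
\gamma_T(v,\mu)=\operatorname*{CT}_{\rho=0}\int_{M(\C)}\int_1^\infty\nu(T,tv,\mu)\,\frac{dt}{t^{1+\rho}}.
\]
Finally, let $E(\tau,s,\varphi_\mu)$ be the standard incoherent Eisenstein series of genus $g$ and weight $k$ (section 3), and let $q^T=e^{2\pi i\tr T\tau}$.

\begin{The}\label{main}
For every $T$, the integral defining $\gamma_T$ converges absolutely for $\operatorname{Re}\rho\gg0$ and continues meromorphically to $\operatorname{Re}\rho>-1/4$. We have
\[
\sum_{T\in\Sym_{n+1}(\Q)}\Big(\chi_T(v,\mu)+\tfrac12\gamma_T(v,\mu)\Big)q^T=(-1)^{n+1}\,\frac{\deg M}{2}\,E'(\tau,0,\varphi_\mu).
\]
\end{The}

No prime and no matrix is excluded, and the Eisenstein series needs no correction terms. Every Schwartz function on $V(\A_f)^g$ is a combination of functions $\varphi_\mu$ for a suitable $L$. For $n=2$, the theorem of \cite{T} concerns the positive definite coefficients supported at an odd inert prime of good reduction, and \cite{CZ} concerns the unimodular lattice. We stress that the theorem is an identity between the numbers just defined. We do not construct classes in the arithmetic Chow group of a toroidal compactification.

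\medskip
The proof has three parts. The first deals with the cusps. Write $E'(\tau,0,\varphi_\mu)=\sum_Te_T(v)q^T$.

\begin{The}\label{arch}
For every $T$ and $v$ there is a constant $C$ such that $|\nu(T,tv,\mu)|\leq Ct^C\Omega^n$ on all of $M(\C)$ for $t\geq1$. Moreover
\[
\int_{M(\C)}\nu(T,tv,\mu)=(-1)^n\deg M\cdot t\frac{d}{dt}e_T(tv).
\]
\end{The}

For isotropic $V$ the relevant theta integral lies outside Weil's range. It nevertheless converges, because $\nu$ is obtained from the Gaussian by a determinant of creation operators, and this kills the constant term at every cusp (section 5).

The second part expresses $\Ht(P)$ by representation densities (Theorem \ref{height}). We use Borcherds products for an induction, as in \cite{BBK}, \cite{Ho} and \cite{BH}. The error terms turn out to be coefficients of modular forms of level prime to $p$, and these must vanish. This way of using modularity goes back to Zhang \cite{Zh}; Luo \cite{Lu} applied it to the unitary Kudla-Rapoport conjecture. The results of \cite{T} and \cite{LZ} are not used.

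The third part determines the behaviour of $e_T(tv)$ as $t\to\infty$ (section 6). For non-maximal $L$ we have no scalar functional equation for $E(\tau,s,\varphi_\mu)$. We construct a series which is odd in $s$ and has the same central derivative up to the factor $\deg M$.

\tableofcontents

\section{Special cycles}

We write $[x,y]=Q(x+y)-Q(x)-Q(y)$. The matrix of a tuple $x$ is $Q(x)=(\frac12[x_i,x_j])$. A lattice is \emph{integral} if $Q$ is integral on it, and $H$ denotes the hyperbolic plane. Put $\bV=\bL_\Q$, $\bk=N/2+1$ and $X=\X_\Q$. Volumes and heights are taken with the usual stack multiplicities.

We recall some facts from \cite{KM}, \cite[\S4]{AGHM} and \cite[\S6]{HM1}, which hold at all primes. The stack $\X$ is smooth of relative dimension $N$. Its Kuga-Satake abelian scheme defines, over each $\Zlp$, a finite morphism to a Siegel moduli stack. There is a quadratic bundle with connection $\bV_{dR}\supset\omega^\perp\supset\omega$, and the Kodaira-Spencer map identifies the tangent bundle with $\mathrm{Hom}(\omega,\omega^\perp/\omega)$. A special endomorphism gives a horizontal section of $\bV_{dR}$ lying in $\omega^\perp$. It lifts along a square zero thickening exactly when its parallel transport remains orthogonal to $\omega$.

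For a positive definite lattice $P$ of rank $r\leq N+1$, the stack $Z(P)$ classifies isometric maps from $P$ to the lattice of special endomorphisms. It is finite and unramified over $\X$. For $r=1$ it is \'etale locally a Cartier divisor with normal bundle $\omega^{-1}$. We always write
\[
d=N-r.
\]
Let $x_1,\dots,x_r$ be a basis of $P$, with matrix $T$. Then $Z(T):=Z(P)$ is open and closed in the fibre product of the divisors $Z(\Z x_i)$. Let $[Z(P)]$ be the corresponding part of their refined intersection product. It lies in the rational Chow group of cycles of absolute dimension $d+1$ on $Z(P)$. By \cite[Proposition 6.1]{Fu} it is the component of that dimension of $(1-c_1(\omega))^r\cap s(Z(P),\X)$. Hence it does not depend on the basis (compare \cite{HM2}). For $r=N+1$, its degree in characteristic $p$ is the Euler-Poincar\'e characteristic of the derived tensor product of the structure sheaves.

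When a prime $p$ is fixed, we also use the models $\X_K$ over $\Zlp$ with arbitrary level $K^p$ away from $p$. Let $\cS_r$ be the space of $\Q$-valued Schwartz functions on $\bV(\A_f^p)^r$. For $K^p$-invariant $\varphi\in\cS_r$ we obtain a class $[Z(T,\varphi)]$ by allowing denominators prime to $p$ and weighting a tuple by the value of $\varphi$ on its \'etale realization.

The generic fibre of $Z(P)$ is empty unless $P_\Q$ embeds in $\bV$. Such an embedding always exists if $d\geq1$. The generic fibre is then a union of Shimura varieties of the orthogonal complement $U$, which has signature $(d,2)$. By M\"obius inversion, the generic fibre $M$ of $[\M]$ is the locus in $Z(\Lambda)_\Q$ where $\Lambda$ is primitive. Witt's theorem for primitive sublattices of unimodular $\Z_\ell$-lattices gives
\begin{equation}\label{unif}
M(\C)=\mathrm{SO}(V)(\Q)\backslash\mathcal D\times\mathrm O(V)(\A_f)/K_L,
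\end{equation}
up to the generic automorphisms $\pm1$. Here $\mathcal D$ is the space of oriented negative planes and $K_L=\ker(\mathrm O(\hat L)\to\mathrm O(L^\vee/L))$. If $L$ is maximal, $K_L$ contains a reflection at each prime, and $M$ is the usual $\GSpin$ Shimura variety.

We call $P$ and $U$ \emph{exceptional} if $d\in\{1,2\}$ and $U$ has Witt index $d$. If $d\in\{1,2\}$ and $U$ is not exceptional, then $U_\ell$ has Witt index less than $d$ for at least two primes $\ell$. Indeed, either $d=2$ and the discriminant is not a square, or $U$ comes from an indefinite quaternion division algebra.

\begin{Lem}\label{dense}
Let $P'$ be a positive definite $\Zlp$-lattice of rank $r+1\leq N+1$. Its non-exceptional direct summands of rank $r$ are $p$-adically dense among all direct summands of rank $r$.
\end{Lem}
\begin{proof}
We may assume $d\in\{1,2\}$. Then $P'$ has rank at least $4$, so $P'_{\Q_\ell}$ represents every $a\in\Q_\ell^\times$. If $P$ is orthogonal to a vector of norm $a$, then $U_\ell=\bV_\ell-P'_{\Q_\ell}+\langle a\rangle$ in the Witt group. For $d=2$, take any $\ell\neq p$ and choose $a$ so that the discriminant of $U_\ell$ is not a square. For $d=1$, the class $\bV-P'_\Q$ has negative discriminant, so it is the class of an anisotropic plane at some $\ell\neq p$. Choose $a$ so that this plane does not represent $-a$. These conditions are $\ell$-adically open, and weak approximation applies.
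\end{proof}

\section{On the structure of special cycles}

We first study vertical components. The argument adapts ideas of Ogus \cite{O}; compare \cite[\S7]{HM1}. Let $\F=\overline{\F}_p$.

\begin{Pro}\label{vert}
An irreducible component $Y$ of $Z(P)_\F$ of dimension greater than $d$ is supersingular, and hence proper. If $P$ is maximal at $p$, then such a component has dimension at most $1$.
\end{Pro}
\begin{proof}
There are finitely many integral overlattices of $P$. Replace $P$ by the largest one whose cycle contains $Y_{\rm red}$. Then $P$ is saturated in the lattice of special endomorphisms at all points $z$ of a dense open subset $Y^\circ$.

Let $\mathbb D$ be the crystalline realization of $\bL$ at $z$. Its Frobenius $F$ has Hodge slopes $(-1,0,\dots,0,1)$ and fixes $P$. The line $\omega_z$ is the image of $\mathbb D\cap F^{-1}(p\mathbb D)$ in $\mathbb D/p$. Consider $\iota:P\otimes\F\to\mathbb D/p$. The tangent space of $Z(P)_\F$ has dimension greater than $N-r$, so $\iota^{-1}(\omega_z)\neq0$.

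{\bf Claim.} \emph{The image of $\iota$ contains $\omega_z$.}

Otherwise $\ker\iota=\iota^{-1}(\omega_z)$. If $y\in P\otimes W(\F)$ lies in $p\mathbb D$, then $F^{-1}y$ reduces into $\omega_z$. So $\ker\iota$ is stable under Frobenius, and it contains a nonzero element of $P/pP$. The corresponding endomorphism is divisible by $p$. This contradicts saturation and proves the claim.

Suppose that $\mathbb D$ is not isoclinic. The two break points of its Newton polygon have height $-1$ and lie on the Hodge polygon. By the Newton-Hodge decomposition \cite[1.6]{Kz}, the slope zero part is an $F$-stable direct summand on which $F$ is bijective. Its reduction contains the image of $\iota$ and does not contain $\omega_z$. This contradicts the claim, so $Y$ is supersingular.

Now let $P$ be maximal. Let $P_0\subset P/pP$ consist of the $x$ with $Q(x)=0$ and $[x,P]=0$. By maximality $Q/p$ is anisotropic on $P_0$, so $\dim P_0\leq2$. A vector whose image spans $\omega_z$ lies in $P_0\otimes\F$. A fixed such vector gives a horizontal section, which by Kodaira-Spencer spans $\omega$ at only finitely many points. Thus $\dim Y^\circ\leq\dim\mathbb P(P_0)\leq1$.
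\end{proof}

\begin{Cor}\label{max}
If $L$ is maximal at $p$, then over $\Zlp$ the cycle $[\M]$ is the image of the fundamental class of the normalization of $\X$ in $M$.
\end{Cor}
\begin{proof}
Each $\Lambda_J$ is maximal at $p$ and has $d=n\geq1$. So $Z(\Lambda_J)$ has the expected dimension and no vertical components.
\end{proof}

This normalization is the model of \cite{AGHM} and \cite{HM1}, and its special divisors are components of pullbacks of those of $\X$. By the projection formula, $\chi_T$ may be computed on it when $L$ is maximal.

Next we consider the cusps, working at a neat level. By \cite[\S5.2]{Ma}, the minimal compactification $\X_K^*$ is projective, a power of $\omega$ extends to an ample line bundle on it, and the fibres of its boundary have dimension at most one. Choose sections $F_i$ of a power $\omega^j$ which generate it on $X_K^*(\C)$, and let $\eta=\frac1{2j}\log\sum\|F_i\|^2$. Then $e^{-\eta}\|\cdot\|$ extends to a Fubini-Study metric, with Chern form $\Omega_{FS}$. The function $\eta$ tends to $\infty$ at the boundary.

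\begin{Lem}
The first and second derivatives of $\eta$ are bounded for the invariant metric.
\end{Lem}
\begin{proof}
Let $\mathfrak S\subset\mathrm{SO}(\bV_\R)$ be a Siegel set, and let $\mathsf l$ span the isotropic line in its flag. View the $F_i$ as homogeneous functions of $z$. The functions $F_i(z)[z,\mathsf l]^j$ extend continuously, without common zero, to the compact closure of $\mathfrak Sz_0$ in the Satake topology \cite{BB}. Also $|[hz_0,\mathsf l]|$ is a constant multiple of the euclidean length of $h^{-1}\mathsf l$. Therefore $\eta(hz_0)=-\log|h^{-1}\mathsf l|+O(1)$ on $\mathfrak S$.

The product of $\mathfrak S$ with a compact set lies in a Siegel set, and finitely many Siegel sets cover the variety. So $\eta$ has uniformly bounded oscillation on balls of radius one. By Cauchy's estimates, the derivatives at $h'=1$ of the functions $h'\mapsto e^{-j\eta(hz_0)}F_i(hh'z_0)$ are bounded independently of $h$. The lemma follows.
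\end{proof}

Fix a smooth concave function $\sigma$ with $\sigma(x)=x$ for $x\leq0$ which is constant for $x\geq1$. Put $\eta_a=a+\sigma(\eta-a)$ and $\|\cdot\|_a=e^{\eta_a-\eta}\|\cdot\|$. These metrics extend to $X_K^*$ and increase to $\|\cdot\|$. By the lemma, their Chern forms satisfy
\begin{equation}\label{dom}
0\leq\Omega_a=\sigma'\Omega+(1-\sigma')\Omega_{FS}-2\sigma''d\eta\wedge d^c\eta\leq C\Omega,
\end{equation}
with $C$ independent of $a$.

Let $Y$ be a horizontal component of a special cycle, and let $\overline Y$ be the closure of its image cycle. Define $\Ht(Y)$ as the limit of the arithmetic self-intersection numbers of $(\omega,\|\cdot\|_a)$ on $\overline Y$, as in \cite{BF}. The function $\eta$ is Lipschitz, hence integrable on $Y(\C)$ by reduction theory. So the limit is finite by (\ref{dom}). By Dini's theorem, every increasing sequence of continuous semipositive metrics with limit $\|\cdot\|$ gives the same value.

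On $\X$ this height is a real number. On $\X_K$ it is well defined in
\[
\R_p=\R\Big/\sum_{\ell\neq p}\Q\log\ell,
\]
and it is compatible with change of $K^p$ and with the Hecke action away from $p$. We write $\equiv$ for equality in $\R_p$. For a proper $Y$ in characteristic $p$, let $\Ht(Y)$ be its $\omega$-degree times $\log p$. By Proposition \ref{vert}, vertical cycles of dimension $d+1$ on $Z(P)$ and all rational equivalences between cycles of that dimension lie on proper components. Thus $\Ht(P)=\Ht([Z(P)])$ is well defined.

\begin{Pro}\label{ind}
Let $Y$ be a horizontal component of a non-exceptional special cycle on $\X_K$. Let $\psi$ be a nonzero rational section of $\omega^c$ on $Y$. Assume that $\log\|\psi\|$ is integrable and that the horizontal components of $\dv\psi$ are special. Then
\[
c\Ht(Y)\equiv\Ht(\dv\psi)-\int_{Y(\C)}\log\|\psi\|\,\Omega^d,
\]
where vertical components are counted by the degrees of their closures.
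\end{Pro}
\begin{proof}
On $\overline Y$ this is the usual formula for the metric $\|\cdot\|_a$, and (\ref{dom}) allows us to let $a\to\infty$. It remains to see that no component of the divisor lies in the boundary. For this it suffices that $\overline Y$ meets the boundary in absolute dimension less than $d$.

This is clear for $d\geq3$. For $d=2$ the space $U$ has no isotropic plane, so the intersection is finite in the generic fibre. For $d\leq1$ some $U_\ell$ with $\ell\neq p$ is anisotropic. The $\ell$-adic monodromy of the abelian scheme over $Y$ lies in $\GSpin(U_\ell)$, which has no nontrivial unipotent element. Hence the abelian scheme has potentially good reduction along every trait, and $Y$ is proper.
\end{proof}

\section{Representation densities and Borcherds products}

Let $U$ be any space of signature $(d,2)$ and let $\varphi\in S(U(\A_f)^r)$. We denote by $E(\tau,s,\varphi)$ the Eisenstein series of genus $r$ attached to the standard section of $\varphi$ and to the archimedean section of scalar weight $k_U=d/2+1$, see \cite{Ku1}. The variable $s$ is normalized so that the identity coset contributes $\varphi(0)\det(v)^{s/2}$. For $r=d+1$ the series is incoherent, and $E(\tau,0,\varphi)=0$ by \cite[Theorem 2.2]{Ku1}.

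Let $\alpha_\ell(T,\varphi_\ell,s)$ be the local density. At an integer $s=j$ it is the density at $T$ of the image under $Q$ of the measure $(\varphi_\ell\otimes1_{(H^j)^r})\,dx$. Here $dx$ is self-dual, and the half-integral matrices have volume one. For nonsingular $T$ it is a polynomial in $\ell^{-s}$. Adding hyperbolic planes does not change the standard section. So we may also allow $\varphi_\ell$ to be a function on $(U_\ell\oplus H^{j_0})^r$, in which case only $j-j_0$ planes are added.

For $T>0$, Shimura's formulas \cite{Sh} give
\begin{equation}\label{coef}
E_T(\tau,s,\varphi)=(-1)^rA(T,\varphi,s)\Psi_T(v,s)q^T,\qquad A(T,\varphi,s)=\alpha_\infty(T,s)\prod_\ell\alpha_\ell(T,\varphi_\ell,s).
\end{equation}
The sign is the quotient of the Weil indices for the signatures $(d+2,0)$ and $(d,2)$. With $z=4\pi v^{1/2}Tv^{1/2}$,
\begin{align*}
\alpha_\infty(T,s)&=2^{-r(r-1)/2}(2\pi)^{rk_U}\pi^{rs/2}\,\Gamma_r(k_U+\tfrac s2)^{-1}\det(T)^{k_U+(s-r-1)/2},\\
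\Psi_T(v,s)&=\Gamma_r(\tfrac s2)^{-1}\int_{y>0}e^{-\tr y}\det(1+z^{-1}y)^{k_U+(s-r-1)/2}\det(y)^{(s-r-1)/2}\,dy.
\end{align*}
The Riesz distribution in the last line is tempered, entire in $s$, and equal to $\delta_0$ at $s=0$. Thus $\Psi_T(v,0)=1$, and $\Psi_T(tv,s)=1+O(1/t)$ locally uniformly in $s$. If $r=d+1$, then $\Psi_T$ is even in $s$, by \cite[Theorem 3.1]{Sh}.

For the characteristic function of $\hat\bL^r$ we omit $\varphi$, and we write $A(P,s)$ if $T$ is the matrix of $P$. In this case $\alpha_\ell(T,s)$ is the Siegel series
\[
\frac{(1-\ell^{-\bk-s})\prod_{i=1}^{[r/2]}(1-\ell^{2i-2\bk-2s})}{1-\chi(\ell)\ell^{r/2-\bk-s}}\,F_\ell(T,\ell^{-\bk-s}),
\]
see \cite{Ka}. The character $\chi$ is the discriminant character of $T$, and the denominator is omitted for odd $r$. The integral polynomial $F_\ell$ equals $1$ if $\ell\nmid\det2T$. Let $\Xi(s)$ be the multiple of
\[
2^{Ns/2}\pi^{-(N+1)s/2}\prod_{j=2}^{N+2}\Gamma\Big(\frac{j+s}2\Big)\cdot\zeta(\bk+s)\prod_{i=1}^{N/2}\zeta(2i+2s)
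\]
with $\Xi(0)=1$. We record three consequences.
\begin{itemize}
\item[(D1)] For $r\leq N+1$, the product $A(T,s)$ with finitely many Euler factors removed has a rational value at $s=0$. This follows from the classical values of Dirichlet $L$-functions.
\item[(D2)] For $r=N$, the function $\Xi(s)A(T,s)$ is a constant multiple of $L^*(1+s,\chi)(\det2T/D_\chi)^{s/2}\prod F_\ell$. Here $\chi$ is odd with conductor $D_\chi$, and $L^*(s,\chi)=(D_\chi/\pi)^{s/2}\Gamma(\frac{s+1}2)L(s,\chi)$.
\item[(D3)] For $r=N+1$, it is a constant multiple of $(\frac12\det2T)^{s/2}\prod F_\ell$, and it is odd in $s$. Indeed, by \cite[Theorem 3.2]{Ka} its factor at $\ell$ is even or odd according as $T$ is split at $\ell$ or not. Since $r\equiv3\bmod8$, the form $T$ is non-split at an odd number of primes.
\end{itemize}

Let $P$ be a positive definite lattice of rank $b$, with a basis of matrix $S$, and let $W=P_\Q$. For $w\in W^r$ and $T>0$, let $S*_wT$ be the matrix of this basis followed by $w+y$, where $y\perp W$ and $Q(y)=T$. For an integral overlattice $P_1$ of $P_\ell$, let $\beta_\ell(P_1,s)$ be the density of its primitive representations by $\bL_\ell\oplus H^s$. Choose a primitive embedding $P_1\subset\bL_\ell\oplus H^{j_0}$. Let $\varphi_{P_1,w}$ be the characteristic function of the set of $y\in(W_\ell^\perp)^r$ with $w+y\in(\bL_\ell\oplus H^{j_0})^r$. The next lemma is a form of Kitaoka's recursion; compare \cite{Ho}.

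\begin{Lem}\label{rec}
With the densities of $T$ formed for $W^\perp$, we have
\begin{align*}
\alpha_\ell(S*_wT,s)&=|\det2S|_\ell^{-r/2}\sum_{P_1}[P_1:P_\ell]^{b-N-1-2s}\beta_\ell(P_1,s)\,\alpha_\ell(T,\varphi_{P_1,w},s),\\
\alpha_\infty(S*_wT,s)&=(\det2S)^{-r/2}\alpha_\infty(S,s)\,\alpha_\infty(T,s).
\end{align*}
\end{Lem}
\begin{proof}
It suffices to treat large integers $s$. Sort the representations of $P$ by their saturation $P_1$. By Witt's theorem those with a given $P_1$ form one orbit of $\mathrm O(\bL_\ell\oplus H^s)$. A change of basis shows that its volume is $[P_1:P_\ell]^{b-N-1-2s}\beta_\ell(P_1,s)$. Now integrate over the remaining $r$ vectors. Passing from their $W$-components to their inner products with the basis of $P$ gives the Jacobian $|\det2S|_\ell^{-r/2}$. The second formula follows from $\Gamma_{b+r}(a)=\pi^{br/2}\Gamma_b(a)\Gamma_r(a-b/2)$.
\end{proof}

In genus one we need the following facts. For $d=0$, let $\kappa(\phi)$ be the part of the constant term of $E'(\tau,0,\phi)$ which does not depend on $v$.

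\begin{Lem}\label{one}
Let $U$ be non-exceptional. Let $\phi=\phi^p\otimes\phi_p$ be rational valued, where $\phi^p$ is a function on $U(\A_f^p)$ and $\phi_p$ is a function on some $U_p\oplus H^{j_0}$. Then
\[
E(\tau,0,\phi)=a_0(\phi)-\sum_{t>0}A(t,\phi,0)q^t
\]
for a constant $a_0(\phi)$, which equals $\phi(0)$ if $d\geq1$. For $d=0$ we have:
\begin{enumerate}
\item If $Q(y_{\ell_0})\neq0$ on the support of $\phi$ for some $\ell_0\neq p$, then $a_0(\phi)=0$ and $\kappa(\phi)\equiv0$.
\item If $\phi_p$ is the characteristic function of a self-dual lattice in $U_p$, then $\kappa(\phi)\equiv2\phi(0)\,L^{*\prime}(1,\chi)/L^*(1,\chi)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The archimedean factor of the $t$-th coefficient vanishes at $s=0$ if $t<0$, and also if $t=0$ and $d\geq1$. In these cases the Euler product can have a pole only in three situations: $d=1$ and $t=0$; or $d=1$ and the complement of $\langle t\rangle$ has square discriminant; or $d=2$, $t=0$ and $U$ has square discriminant. In each of them some $U_\ell$ with $\ell\neq p$ is anisotropic, and then $\alpha_\ell(t,\phi_\ell,0)=0$. This cancels the pole and proves the assertions for $d\geq1$.

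For $d=0$ the constant term of $E(\tau,s,\phi)$ is
\[
\phi(0)v^{s/2}-v^{-s/2}\frac{L^*(s,\chi)}{L^*(1+s,\chi)}\prod_\ell m_\ell(s),\qquad
m_\ell(s)=|D_\chi|_\ell^{-1/2}\frac{L_\ell(1+s,\chi)}{L_\ell(s,\chi)}\alpha_\ell(0,\phi_\ell,s).
\]
The normalized intertwining integrals $m_\ell$ lie in $\Q(\ell^{-s})$ and are regular at $0$. They equal $1$ for self-dual lattices. In case 1, $\alpha_{\ell_0}(0,\phi_{\ell_0},s)$ is a polynomial in $\ell_0^{-s}$ which vanishes at $s=0$, so $a_0(\phi)=0$ and $\kappa(\phi)\in\Q\log\ell_0$. In case 2, incoherence gives $\prod m_\ell(0)=\phi(0)$. Now differentiate, using $L^*(s,\chi)=L^*(1-s,\chi)$.
\end{proof}

We quote three results on weakly holomorphic forms $f=\sum c(t)q^t$ with values in the Weil representation. Put $c_0=c(0)(0)$, and let $\Theta(f)$ be the regularized theta lift.
\begin{itemize}
\item[(B1)] (\cite[Theorem A]{HM1}) Let $f$ have weight $1-N/2$ and coefficients in $\cS_1\otimes1_{\bL_p}$. After multiplying $f$ by a positive integer, there is a rational section $\psi$ of $\omega^{c_0}$ on $\X_K$, for small $K^p$, with $-2\log\|\psi\|=\Theta(f)$ and $\dv\psi=\sum_{t>0}Z(t,c(-t))$.
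\item[(B2)] (\cite{Ku2} for $d\geq1$; \cite{Sc} and \cite[\S4]{BY1} for $d=0$) Let $U$ be non-exceptional, and let $f$ have weight $1-d/2$ and values in $S(U(\A_f))$. Then $\Theta(f)$ is integrable on the Shimura variety of $U$. Its mean value is
\[
-2\sum_{t>0}A'(t,c(-t),0)\quad(d\geq1),\qquad\kappa(c(0))-\sum_{t>0}A'(t,c(-t),0)\quad(d=0).
\]
For $d\geq1$, the volume of $Z(t,\phi)$ is $A(t,\phi,0)$ times that of the Shimura variety.
\item[(B3)] (\cite[Theorem 3.1]{Bo}, \cite{Mc}) Let $n_0$ be prime to $p$, and consider functions $\varphi$ on $n_0^{-1}\bL/n_0\bL$. Write $\varphi_t$ for the even part of $\varphi\cdot1_{\{Q\in t+\Z\}}$. A \emph{principal part} is a finite sum $\sum_{t\geq0}c(-t)q^{-t}$ with rational $c(-t)=c(-t)_t$. A linear form on principal parts which kills those of all forms $f$ is of the shape $\sum b_t(c(-t))$, where $G(\tau,\varphi)=\sum_{t\geq0}b_t(\varphi_t)q^t$ is a holomorphic modular form of weight $\bk$ with values in the dual Weil representation.
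\end{itemize}

The last assertion of (B2) gives Siegel's formula
\begin{equation}\label{siegel}
\deg Z(T,\varphi)=A(T,\varphi,0)\deg X_K
\end{equation}
for $T>0$ of size $r\leq N$ and any $\varphi\in S(\bV(\A_f)^r)$. Indeed, by Lemma \ref{dense} we may view $Z(T,\varphi)$ as a special divisor on a non-exceptional cycle. Induction and Fubini's theorem, as in Lemma \ref{rec}, then apply.

\section{Calculation of heights}

Put $\epsilon_r=1$ for $r\leq N$ and $\epsilon_{N+1}=\frac12$.

\begin{The}\label{height}
For every positive definite lattice $P$ of rank $r\leq N+1$,
\[
\Ht(P)=\epsilon_r\deg X\cdot\frac d{ds}\Big|_{s=0}\Xi(s)A(P,s).
\]
\end{The}

The logarithms of the primes are linearly independent over $\Q$. It is therefore enough to prove this in $\R_p$ for each $p$. Fix $p$. For $T>0$ and $\varphi\in\cS_r$, completed at $p$ by $1_{\bL_p^r}$, put
\[
\Delta(T,\varphi)=\frac{\Ht[Z(T,\varphi)]}{\deg X_K}-\epsilon_r\frac d{ds}\Big|_{s=0}\Xi(s)A(T,\varphi,s)\ \in\R_p.
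\]
By (D1), the derivative of an Euler factor at $\ell\neq p$ contributes an element of $\Q\log\ell$. Thus we may change finitely many such factors, provided that they remain rational polynomials in $\ell^{-s}$ with the same value at $0$.

It follows that $\Delta$ is invariant under $\GL_r(\Zlp)$. It also follows that $\Delta(T,\varphi)$ depends only on the restriction of $\varphi$ to $O_T=\{x\in\bV(\A_f^p)^r;\ Q(x)=T\}$. The group $\GSpin(\bV)(\A_f^p)$ is transitive on $O_T$ and preserves $\Delta$. So $\Delta(T,\cdot)$ is a multiple of a $\Q$-valued invariant measure. We call the $\Zlp$-lattice $P$ with matrix $T$ \emph{bad} if this multiple is nonzero. A bad lattice is integral and has $O_T\neq\emptyset$. We must show that there are none.

We call an integral $P$ \emph{regular} if $\det2T$ is a unit, or if $p=2$, $r$ is odd and $\frac12\det2T$ is a unit.

For the next two propositions, let $P$ be integral and non-exceptional of rank $r\leq N$, and let $W=P_\Q$. Fix $x_0\in O_T$, rational if $W$ embeds in $\bV$. It gives a decomposition $\bV(\A_f^p)=W(\A_f^p)\perp U^p$. If $W$ does not embed, then $d=0$ and only $U\oplus H^{j_0}$ exists over $\Q$. This is enough to define the Eisenstein series of Lemma \ref{one}, and its first assertion and part 1 hold with the same proof.

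Fix a prime $\ell_0\neq p$. Let $\cS^\circ\subset\cS_1$ consist of the functions supported on vectors $w+y$ with $Q(y_{\ell_0})\neq0$. We take $K^p$ small enough to fix the elements of $\cS_1$ in use. Let $\varphi_T\in\cS_r$ be $K^p$-invariant and restrict on $O_T$ to the characteristic function of $K^px_0$.

\begin{Pro}\label{rel}
Let $f$ be as in {\rm(B1)}, with $c(-t)\in\cS^\circ$ for $t>0$. Put
\[
\Sigma(f)=\sum_{w\in W,\ t>0}\Delta\big(T*_wt,\ \varphi_T\otimes c(-t-Q(w))\big).
\]
\begin{enumerate}
\item If also $c(0)\in\cS^\circ$, then $\Sigma(f)=0$.
\item If $P$ is regular, then $\Sigma(f)=c_0\,\Delta(T,\varphi_T)$.
\end{enumerate}
\end{Pro}
\begin{proof}
Let $Z=Z(T,\varphi_T)$. By the support condition, only nonsingular fundamental matrices occur in the intersection of $Z$ with $\dv\psi$. In particular $\psi$ restricts to a nonzero section on each horizontal component. Apply Proposition \ref{ind} to these components; integrability follows from (B2), as we see below. On the vertical part of $[Z]$, which is proper, take degrees. We obtain
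\begin{equation}\label{geo}
c_0\Ht[Z]\equiv\sum_{w,\ t>0}\Ht\big[Z(T*_wt,\varphi_T\otimes c(-t-Q(w)))\big]+\frac12\int_{Z(\C)}\Theta(f)\,\Omega^d.
\end{equation}

Write $A(T,\varphi_T,s)=\sum_{P_1}B_{P_1}(s)$ according to the saturation $P_1$ of $P$ at $p$. Put
\[
f_{P_1}=\sum_{w\in W}q^{Q(w)}f(\tau)(w+\cdot)\otimes\varphi_{P_1,w}=\sum_tc_{P_1}(t)q^t.
\]
This is a weakly holomorphic form of weight $1-d/2$, with $c_{P_1}(0)(0)=c_0$. By (\ref{siegel}), the part of $Z(\C)$ with saturation $P_1$ has volume $B_{P_1}(0)\deg X_K$. On it the Siegel theta function factors, and $\Theta(f)$ restricts to $\Theta(f_{P_1})$. The choice of the primitive embedding of $P_1$ does not affect the Eisenstein series. By (B2), the last term of (\ref{geo}), divided by $\deg X_K$, is
\[
\mathcal K-\epsilon_{r+1}\sum_{P_1}B_{P_1}(0)\sum_{t>0}A'(t,c_{P_1}(-t),0).
\]
Here $\mathcal K=0$ if $d\geq1$, and $\mathcal K=\frac12\sum B_{P_1}(0)\kappa(c_{P_1}(0))$ if $d=0$.

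In computing $\Delta$ we may replace $A(T*_wt,\varphi_T\otimes\varphi,s)$ by
\[
\sum_{P_1}B_{P_1}(s)\,A(t,\varphi(w+\cdot)\otimes\varphi_{P_1,w},s).
\]
Indeed, Lemma \ref{rec} gives the exact factorization at $\infty$, at $p$ and at almost all other primes. At the remaining primes it holds at $s=0$ by Fubini's theorem. Combining these formulas, we get
\[
\Sigma(f)=\frac{c_0\Ht[Z]}{\deg X_K}-\mathcal K-\epsilon_{r+1}\sum_{P_1}(\Xi B_{P_1})'(0)\sum_{t>0}A(t,c_{P_1}(-t),0).
\]
Pairing $f_{P_1}$ with the holomorphic series of Lemma \ref{one} gives a weakly holomorphic form of weight $2$ and level one. Its constant term vanishes. Hence the inner sum equals $a_0(c_{P_1}(0))$.

If $d\geq1$, this equals $c_0$. Then $\Sigma(f)=c_0\Delta(T,\varphi_T)$, which gives both assertions. Let $d=0$. In case 1 we have $c_0=0$, and the other two terms vanish by part 1 of Lemma \ref{one}. In case 2 the lattice $P$ has even rank, so it is self-dual and embeds in $\bL_p$, and only $P_1=P$ occurs. The inner sum vanishes by incoherence. Part 2 of Lemma \ref{one} and (D2) give $\mathcal K\equiv c_0(\Xi B_P)'(0)$.
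\end{proof}

For $t>0$ choose a $\Q$-valued invariant measure $\mu_t$ on $\{y\in U^p;\ Q(y)=t\}$. Together with a fixed measure on $O_T$, it gives a measure on $O_{T*_wt}$. Let $\delta(w,t)\in\R_p$ be the ratio of $\Delta(T*_wt,\cdot)$ to this measure, and let it be $0$ if the set is empty. It vanishes unless $w\in P^\vee$. It depends only on the class of $w$ in the finite $p$-group $D=P^\vee/P$.

\begin{Pro}\label{mod}
Let $\varphi^\flat$ be a rational Schwartz function on $U^p$ supported where $Q(y_{\ell_0})\neq0$, and let $\lambda:\R_p\to\Q$ be linear. Then the series
\[
F_w=\sum_{t>0}\lambda(\delta(w,t))\,\mu_t(\varphi^\flat)\,q^t\qquad(w\in D)
\]
are holomorphic modular forms of weight $1+d/2$ for a congruence subgroup. For some $n_0$ prime to $p$, the vector $F=(F_w)$ transforms under $\Gamma(n_0)$ by the dual Weil representation of $D$, up to eighth roots of unity.
\end{Pro}
\begin{proof}
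For a rational Schwartz function $\phi$ on $W(\A_f^p)$, let $\theta_{\phi,w}=\sum_{x\in w+P}\phi(x)q^{Q(x)}$ and $\varphi=\phi\otimes\varphi^\flat$. Consider $\lambda\circ\Sigma$ on the principal parts with $c(-t)\in\Q\varphi_t$ for all $t\geq0$. By Proposition \ref{rel} it kills those which come from forms $f$. It therefore extends to a linear form as in (B3). Hence $G_\phi=\sum_w\theta_{\phi,w}F_w$ is a holomorphic modular form of weight $\bk$ and level prime to $p$.

We now divide by the theta series, in the spirit of \cite{HM2}. Let $\phi$ run through the characteristic functions of shrinking neighbourhoods of some $x\in P^\vee$. Then the vector $(\theta_{\phi,w})_w$ tends to $q^{Q(x)}$ times a basis vector. So for each $\tau_0$ there are functions $\phi_i$ for which the matrix $(\theta_{\phi_i,w}(\tau_0))$ is invertible. By Cramer's rule, each $F_w$ is the expansion of a quotient of modular forms which is holomorphic at $\tau_0$. A suitable $\Gamma(n_0)$ with $p\nmid n_0$ acts on the span of the $\phi_i$ by scalars, and the transformation law follows.

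At any cusp we have Laurent series $\tilde F_w$, invertible linear combinations of the transforms of the $F_w$, such that $\sum_w\theta_{\phi,w}\tilde F_w$ has no negative exponents for any $\phi$. The same limit shows that $q^{Q(x)}\tilde F_w$ has none, for every $x\in w+P$. This set is dense in $W_\R$, so $Q(x)$ can be arbitrarily small. Thus $F$ is holomorphic at the cusps.
\end{proof}

We will twice use the following classical fact.
\begin{itemize}
\item[$(*)$] Let $\ell\nmid n_0$. A modular form of positive integral weight for $\Gamma(n_0)$, all of whose exponents are divisible by $\ell$, is zero.
\end{itemize}
Indeed, it is invariant under the group generated by $\Gamma(n_0)$ and $\tau\mapsto\tau+n_0/\ell$. This group contains elements of non-integral trace, so it is not discrete, and hence it is dense in $\SL_2(\R)$.

\begin{proof}[Proof of Theorem \ref{height}]
We use descending induction on the rank. Suppose that there are no bad lattices of rank greater than $r'$. We exclude bad lattices of rank $r'$ in three steps.

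{\bf First step.} \emph{A regular non-exceptional lattice $P$ of rank $r'$ is not bad.}

If $r'=N+1$, then $T$ is split at $p$. So it is non-split at some $\ell\neq p$, and $O_T=\emptyset$. Let $r'\leq N$. By induction $\Sigma(f)=0$, so by Proposition \ref{rel} it suffices to find one admissible $f$ with $c_0\neq0$. Take a nonzero $\varphi\geq0$ in $\cS^\circ$. Suppose that $c_0=0$ for all $f$ with $c(-t)\in\Q\varphi_t$ for $t>0$. Then (B3) gives a form $G$ with $b_0(\varphi')=\varphi'(0)$ for all $\varphi'$, and with $G(\tau,\varphi)=0$. Applying $\tau\mapsto-1/\tau$ shows that the Fourier transform of $\varphi$ vanishes at $0$. This is absurd.

This settles $r'=0$. From now on let $r'=r+1\geq1$.

{\bf Second step.} \emph{A non-exceptional lattice of rank $r+1$ is not bad.}

Suppose the contrary. Among all pairs of a bad non-exceptional $P'$ and a direct summand $P$ of rank $r$, choose one for which $\det P$ has minimal valuation. By Lemma \ref{dense} we may assume that $P$ is non-exceptional. Let $T*_{w_0}t_0$ be the matrix of $P'$.

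If $d-1\in\{1,2\}$, choose $\ell_0\neq p$ so that the complement of $P'$ has Witt index less than $d-1$ at $\ell_0$. Otherwise take any $\ell_0\neq p$. Choose $\varphi^\flat\geq0$ with $\mu_{t_0}(\varphi^\flat)>0$, supported where $Q(y_{\ell_0})\in t_0\Q_{\ell_0}^{\times2}$. Choose $\lambda$ so that $F\neq0$.

Every nonzero coefficient of $F$, of index $(w,t)$, gives a bad non-exceptional lattice $P''=P+\Zlp(w+y)$ with $Q(y)=t$. Its direct summands of rank $r$ are the complements of the primitive vectors $\xi\in P''^\vee$, and they have determinant $[\xi,\xi]\det P''$. The summand $P$ belongs to $\xi=y/2t$. By minimality, $4tQ(\xi)$ is integral for all $\xi\in P''^\vee$. Explicitly,
\begin{equation}\label{min}
4tQ(x)+(j-[x,w])^2\in\Zlp\qquad\text{for all }x\in P^\vee,\ j\in\Z.
\end{equation}
Comparing $j=0$ and $j=1$ gives $2w=0$ in $D$.

Let $B\subset D$ be generated by the $w$ with $F_w\neq0$. The group $\Gamma(n_0)$ is dense in $\SL_2(\Z_p)$. So the span of the values of $F$ is stable under the Fourier transform of $D$ and under multiplication by $e^{2\pi iQ}$. All its elements are supported on $B$, and hence invariant under translation by $B^\perp$. It follows that $B^\perp\subset B$ and that $Q$ vanishes on $B^\perp$.

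{\bf Claim.} $B=0$.

This is clear for odd $p$. Let $p=2$, and suppose that $(w,t)$ occurs with $w\neq0$. Since $2B=0$, we have $2D\subset B^\perp$. Thus $4Q(x)$ is integral for all $x\in P^\vee$. As $t+Q(w)$ is integral, so is $4t$. By (\ref{min}),
\[
4t\cdot4Q(x)+(2[x,w])^2\in4\Z_{(2)}.
\]
For some $x$ the number $2[x,w]$ is odd, so $4t$ is a unit. Then $2[x,w]$ and $4Q(x)$ have the same parity for all $x$, which determines $w$. Hence $B=\{0,w\}$. Since $4Q(w)$ is odd, $w\notin B^\perp$. So $B^\perp=0$ and $|D|=2$. Now $\det P''=2t\det P$ is a unit, and $P''$ is regular. This contradicts the first step and proves the claim.

We conclude that $D=B^\perp=0$. If $t$ is a unit, then $P\perp\langle t\rangle$ is regular. By the first step all exponents of $F$ are therefore divisible by $p$. Applying $(*)$ to $F^8$ gives a contradiction.

{\bf Third step.} \emph{An exceptional lattice $P'$ of rank $r+1$ is not bad.}

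Otherwise choose a non-exceptional direct summand $P$ of rank $r$, and data for which some $F_w\neq0$. By the second step, an exponent $t$ occurs in $F_w$ only if $U\cong\langle t\rangle\perp U'$ with $U'$ exceptional.

If $d=3$, then $F_w$ has weight $5/2$ and its exponents lie in one square class. By Vign\'eras \cite[Th\'eor\`eme 3]{V}, a nonzero form of half-integral weight with this property has weight $1/2$ or $3/2$.

If $d=2$, then $U=H\perp U_0$, where $U_0$ is similar to the norm form of a real quadratic field and represents each $t$. After rescaling $\tau$, we have a nonzero form of weight $2$ on some $\Gamma_1(n_1)$ whose exponents have even valuation at almost all inert primes $\ell$. Its image under the Hecke operator $T_\ell$ is a series in $q^\ell$, hence zero by $(*)$. The common kernel of these operators contains an eigenform. This is not an Eisenstein series, since those have eigenvalues of absolute value at least $\ell-1$. We obtain a newform of weight $2$ equal to its twist by an even quadratic character. This is impossible by \cite[\S4]{R}.
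\end{proof}

\section{The archimedean contribution}

We return to $V$ and prove Theorem \ref{arch}. Fix $z_0\in\mathcal D$. Use orthonormal coordinates $x=(x^+,x^-)$ with $[x,x]=|x^+|^2-|x^-|^2$ and $x^-\in z_0$. For $x\in V_\R^g$, let $x_{aj}$ ($1\leq a\leq n$, $1\leq j\leq g$) be the coordinates of $x^+$. Put
\[
\phi_0=e^{-\pi(|x^+|^2+|x^-|^2)},\qquad\mathsf D_{aj}=\sqrt\pi\Big(x_{aj}-\frac1{2\pi}\frac\partial{\partial x_{aj}}\Big).
\]
Let $\mathsf M_i$ be the minor of the matrix $(\mathsf D_{aj})$ which omits the $i$-th column. Define $\tilde\nu\in S(V_\R^g)$ by $\nu(x)e^{-2\pi\tr Q(x)}=\tilde\nu(x)\Omega^n$ at $z_0$.

\begin{Lem}\label{fock}
We have $\tilde\nu=\frac1{n!}\sum_i\mathsf M_i^2\phi_0$ and $\tilde\nu(0)=(-1)^ng$. If $\mathsf l\in V_\R$ is a nonzero isotropic vector and $x\in(\mathsf l^\perp)^g$, then
\[
\int_{\R^g}\tilde\nu(x+\mathsf l\xi)\,d\xi=0.
\]
\end{Lem}
\begin{proof}
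Normalize $[z_0,\bar z_0]=-2$, and take the coordinates $z=z_0+\zeta+O(\zeta^2)$ with $\zeta\in\C^n$. At $z_0$ we have $\Omega=\frac i{4\pi}\sum d\zeta_a\wedge d\bar\zeta_a$ and
\[
\varphi_{KM}(x_j)=e^{-2\pi|x_j^-|^2}\frac i{4\pi}\sum_{a,b}(4\pi x_{aj}x_{bj}-\delta_{ab})\,d\zeta_a\wedge d\bar\zeta_b.
\]
Also $\mathsf D_{aj}\mathsf D_{bj}\phi_0=(4\pi x_{aj}x_{bj}-\delta_{ab})\phi_0$. The operators commute, so the wedge product over $j\neq i$ gives $\mathsf M_i^2\phi_0\cdot\Omega^n/n!$. The value at $0$ follows from $\varphi_{KM}(0)=-\Omega$.

The function $\tilde\nu$ is invariant under $\mathrm O(n)\times\mathrm O(2)$. So we may assume that $\mathsf l$ is the sum of the $n$-th positive basis vector and a negative one. Call the coordinates along the latter $y_j$. The integral in the lemma kills the images of $x_{nj}-y_j$ and of $\partial/\partial x_{nj}+\partial/\partial y_j$. Under the integral, $\mathsf D_{nj}$ may thus be replaced by $\sqrt\pi(y_j+\frac1{2\pi}\partial/\partial y_j)$. This operator commutes with all $\mathsf D_{ai}$ and kills $\phi_0$. Finally, every monomial of $\mathsf M_i$ contains some $\mathsf D_{nj}$.
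\end{proof}

Related vanishing results for Kudla-Millson forms are due to Funke and Millson \cite{FM}. Consider the theta function on $\mathrm O(V)(\A)$,
\[
\theta(\tau,h)=\sum_{x\in V^g}\varphi_\mu(h_f^{-1}x)\,\tilde\nu(h_\infty^{-1}xv^{1/2})\,e^{2\pi i\tr uQ(x)}.
\]
By construction $\theta\cdot\Omega^n=\sum_T\nu(T,v,\mu)q^T$.

\begin{proof}[Proof of Theorem \ref{arch}]
We begin with the estimate. On the set $Q(x)=T$, the difference $|x^+|^2-|x^-|^2$ for the tuple $h^{-1}xv^{1/2}$ is constant. So the term of $\nu(T,tv,\mu)$ indexed by $x$ is at most $Ct^Ce^{-c|h^{-1}x|^2}\Omega^n$ for $t\geq1$. Summing gives
\begin{equation}\label{est1}
|\nu(T,tv,\mu)|\leq C(t\|h\|)^C\Omega^n.
\end{equation}
This suffices if $V$ is anisotropic.

Otherwise we may let $h$ range over a Siegel set. Write $V=V_0\perp\langle\mathsf l,\mathsf l'\rangle$ with a hyperbolic pair $\mathsf l,\mathsf l'$, such that $h\mathsf l=a\mathsf l$ and $\|h\|\leq Ca$. Write $x=x_0+\mathsf l\xi+\mathsf l'\xi'$, and apply Poisson summation in $\xi$ to $\theta(u+itv,h)$. Let $\xi^*$ be the dual variable, and let $\hat\nu$ be the partial Fourier transform of $\tilde\nu$. It is a polynomial times a Gaussian. Up to a factor $Ca^gt^{-g/2}$ and phases, the terms are
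\[
\hat\nu\big(\ast,\ a(\xi^*-\xi'u)(tv)^{-1/2},\ a\xi'(tv)^{1/2}\big),
\]
where $\ast$ is the $V_0$-component of $h^{-1}x(tv)^{1/2}$.

By Lemma \ref{fock} the terms with $\xi^*=\xi'=0$ vanish. In every other term one of the last two arguments has length at least $ca/\sqrt t$. Hence $|\theta(u+itv,h)|\leq C(at)^Ce^{-ca^2/t}$, uniformly in $u$. In particular $\theta$ is rapidly decreasing in $h$. Taking the $T$-th Fourier coefficient, we get
\begin{equation}\label{est2}
|\nu(T,tv,\mu)|\leq C(at)^Ce^{Ct-ca^2/t}\,\Omega^n.
\end{equation}
Use (\ref{est1}) for $a\leq C't$ and (\ref{est2}) for $a\geq C't$, with $C'$ large. This proves the estimate.

The identity now follows the method of \cite{GS}. Since $\dim V=g+1\geq3$, the Siegel-Weil formula says that the Eisenstein series of the section $\Phi_{\tilde\nu}\otimes\Phi_{\varphi_\mu}$ at $s=0$ is twice the regularized mean value of $\theta$ on $\mathrm O(V)(\Q)\backslash\mathrm O(V)(\A)$. See \cite{KRa}, \cite{I} and \cite[\S7]{GQT}. The regularization of \cite{I} applies a Hecke operator of $\mathrm O(V)$ and divides by its degree. It does not change the mean value of an integrable function. By (\ref{unif}), this mean value is $(\deg M)^{-1}\int_{M(\C)}\theta\,\Omega^n$.

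Let $\mathcal L$ be the antiholomorphic derivative in the direction $v$, normalized so that $\mathcal L(b(v)q^T)=\frac d{dt}b(tv)|_{t=1}\,q^T$. On the group it is given by the $\mathrm O(g)$-fixed vector of $\mathfrak p^-$. Let $\Phi^k(s)$ be the section of weight $k$. Then $\mathcal L\Phi^k(s)$ is an $\mathrm{SO}(g)$-fixed vector in the $\mathrm U(g)$-type $\det^k\otimes\Sym^2(\C^g)^*$. Its value at the identity is $gs/2$.

The Gaussian has weight $k-2$, and the $\mathsf M_i$ span $\det\otimes(\C^g)^*$. By Lemma \ref{fock}, $\Phi_{\tilde\nu}(s)$ is an $\mathrm{SO}(g)$-fixed vector in the same type, with value $(-1)^ng$ at the identity. This type has multiplicity one in the induced representation, and its fixed vectors form a line. Therefore $\mathcal L\Phi^k(s)=(-1)^n\frac s2\Phi_{\tilde\nu}(s)$. Forming Eisenstein series and differentiating at $s=0$ gives
\[
\mathcal LE'(\tau,0,\varphi_\mu)=\frac{(-1)^n}{\deg M}\int_{M(\C)}\theta\,\Omega^n.
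\]
It remains to compare Fourier coefficients.
\end{proof}

\section{The connection to the central derivative}

For an isotropic subgroup $I\subset L^\vee/L$, let $\varphi_{\mu,I}$ be the characteristic function of $\mu+\hat L_I^g$ if $\mu\perp I$, and zero otherwise. Let $B(\Lambda_I,s)=\alpha_\infty(\Lambda_I,s)\prod_\ell\beta_\ell(\Lambda_I,s)$. Define
\[
b_I(s)=\deg X\cdot\Xi(s)B(\Lambda_I,s)\sum_{J\subset I}m(J)[I:J]^{-s},\qquad
\cE(\tau,s)=\sum_Ib_I(s)E(\tau,s,\varphi_{\mu,I}).
\]
We have $b_0(0)=\deg M$ by (\ref{siegel}), and $b_I(0)=0$ for $I\neq0$. All the series $E(\tau,s,\varphi_{\mu,I})$ are incoherent and vanish at $s=0$. Hence
\begin{equation}\label{same}
\cE'(\tau,0)=\deg M\cdot E'(\tau,0,\varphi_\mu).
\end{equation}

Both sides of Theorem \ref{main} are equivariant under $\SL_g(\Z)$. So it suffices to consider $T=\diag(T_0,0)$, with $T_0$ nonsingular of size $r=g-e$. Let $v_1$ be the upper left block of $v$ of size $r$, and let $v_2$ be its Schur complement. For $T_0>0$ we have $\covol(C_J)=[\Z^e:C_J]\det(v_2)^{-1/2}$, and we put
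\[
\cA_T(s)=\sum_Ib_I(s)\,A(T_0,\varphi_{\mu,I}(\cdot,0),s).
\]

\begin{Lem}\label{AT}
For $T_0>0$ we have $\cA_T(s)=\deg X\sum_Jm(J)\,[\Z^e:C_J]^{-s}\,\Xi(s)A(P_J,s)$.
\end{Lem}
\begin{proof}
Write $\mu=(\mu',\mu'')$ according to $g=r+e$. Let $J'$ be generated by $J$ and the entries of $\mu''$, so that $[\Z^e:C_J]=[J':J]$. The lattice $P_J$ has matrix $S*_{\tilde\mu'}T_0$, where $S$ is the matrix of $\Lambda_{J'}$.

The integral overlattices of $\Lambda_{J'}$ are the $\Lambda_I$ with $I\supset J'$ isotropic. Gluing $\Lambda_I$ to $L_I$ gives a primitive embedding of $\Lambda_I$ into a lattice locally isometric to $\bL$. For this embedding $\varphi_{\Lambda_I,\tilde\mu'}=\varphi_{\mu',I}$. Lemma \ref{rec} and the product formula now give
\[
A(P_J,s)=\sum_{I\supset J'}[I:J']^{-s}B(\Lambda_I,s)\,A(T_0,\varphi_{\mu',I},s).
\]
Finally, $\varphi_{\mu,I}(\cdot,0)$ equals $\varphi_{\mu',I}$ if $\mu''\in I^e$, and vanishes otherwise. Summing over $J$ proves the lemma.
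\end{proof}

\begin{Pro}\label{odd}
We have $\cE(\tau,-s)=-\cE(\tau,s)$.
\end{Pro}
\begin{proof}
Let $T>0$ have size $g$. Then each $P_J$ has rank $N+1$, so $\cA_T$ is odd by Lemma \ref{AT} and (D3). Since $\Psi_T$ is even, (\ref{coef}) shows that the $T$-th coefficient of $\cE(\tau,s)+\cE(\tau,-s)$ vanishes.

By Langlands' functional equation, this sum is the Eisenstein series of a meromorphic section $\Phi^k(s)\otimes\Phi_f(s)$. Take a general $s$ with large real part. The restriction of $\Phi_f(s)$ to the big cell is a continuous integrable function on $\Sym_g(\A_f)$. Its Fourier transform vanishes at the positive definite rational matrices, and these are dense. The big cell is dense as well, so $\Phi_f(s)=0$.
\end{proof}

\begin{Pro}\label{asy}
For every $T$ there is a constant $a_T$ such that, as $t\to\infty$,
\[
(-1)^g\,\frac{\deg M}2\,e_T(tv)=a_T\log t+\chi_T(v,\mu)+O(t^{-1/4}).
\]
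\end{Pro}
\begin{proof}
Let $\xi$ be the confluent hypergeometric integral of \cite{Sh}, and put
\[
\mathcal W(v_1,s)=e^{2\pi\tr T_0v_1}\det(v_1)^{s/2}\,\xi(v_1,T_0;k+\tfrac s2,\tfrac s2).
\]
For $\operatorname{Re}s\gg0$, sort the terms of $\cE$ by Bruhat cells and apply Poisson summation. Only the cells of rank $r+i$ with $0\leq i\leq e$ contribute to the $T$-th coefficient. Such a cell gives a sum over the direct summands $\mathfrak a\subset\Z^e$ of rank $i$. Each term is a function of $s$ times
\[
\det(v)^{s/2}\,\xi\big(v|_{\Z^r\oplus\mathfrak a},\diag(T_0,0_i);k+\tfrac s2,\tfrac s2\big)\,e^{2\pi i\tr Tu}.
\]
By the reduction formula for singular arguments \cite[\S4]{Sh}, this is a function of $s$ times $\det(v_2)^{s/2}\det(v_2|_{\mathfrak a})^{-s-(e-i)/2}\,\mathcal W(v_1,s-i)q^T$. Thus
\[
\cE_T(\tau,s)q^{-T}=\sum_{i=0}^e\mathcal G_i(v_2,s)\,\mathcal W(v_1,s-i),
\]
where $\mathcal G_i$ is homogeneous in $v_2$ of degree $(\frac e2-i)s-\frac12i(e-i)$. These degrees are distinct for general $s$. Rescaling $v_2$ and solving a Vandermonde system shows that each summand continues meromorphically. We estimate the summands on a small circle around $s=0$ which avoids their poles, and recover the derivative by Cauchy's formula.

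{\bf First case.} \emph{$T_0$ is not positive definite.} By \cite[Theorem 4.2]{Sh}, $\xi(tv_1,T_0;\cdot,\cdot)$ is bounded, locally uniformly in its parameters, by a power of $t$ times $e^{-2\pi t\varsigma}$. Here $\varsigma$ is the sum of the absolute values of the eigenvalues of $T_0v_1$. Since $\varsigma>\tr T_0v_1$, all summands decay exponentially. This agrees with $\chi_T=0$.

{\bf Second case.} \emph{$T>0$.} By (\ref{coef}) and (\ref{same}), $\deg M\cdot e_T(v)=(-1)^g\cA_T'(0)$. By Lemma \ref{AT} and Theorem \ref{height}, $\frac12\cA_T'(0)=\chi_T(v,\mu)$.

{\bf Third case.} \emph{$T_0>0$ and $e\geq1$.} Now $\mathcal W(tv_1,s-i)$ is bounded, so the summands with $0<i<e$ are $O(t^{-1/4})$. The summand $i=0$ is $\det(v_2)^{s/2}$ times a coefficient in genus $r$. By (\ref{coef}) it equals $(-1)^r\cA_T(s)\det(v_2)^{s/2}\Psi_{T_0}(v_1,s)$. Comparing degrees in Proposition \ref{odd}, we see that the summand $i=e$ at $s$ is minus the summand $i=0$ at $-s$. Therefore
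\[
\deg M\cdot e_T(tv)=2(-1)^r\frac d{ds}\Big|_{s=0}\Big(\cA_T(s)\det(tv_2)^{s/2}\Big)+O(t^{-1/4}).
\]
By Lemma \ref{AT},
\[
\cA_T(s)\det(v_2)^{s/2}=\deg X\sum_Jm(J)\covol(C_J)^{-s}\,\Xi(s)A(P_J,s).
\]
By Theorem \ref{height} and (\ref{siegel}), its derivative at $0$ is $(-1)^e\chi_T(v,\mu)$. The factor $t^{es/2}$ contributes a multiple of $\log t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\phi(t)=(-1)^g\frac{\deg M}2e_T(tv)$. By Theorem \ref{arch}, the double integral defining $\gamma_T$ converges absolutely for $\operatorname{Re}\rho\gg0$, and half of it equals
\[
-\int_1^\infty\phi'(t)\,t^{-\rho}\,dt=\phi(1)-\rho\int_1^\infty\phi(t)\,\frac{dt}{t^{1+\rho}}.
\]
By Proposition \ref{asy}, the right hand side is $\phi(1)-\chi_T(v,\mu)-a_T/\rho$ plus $\rho$ times a function holomorphic for $\operatorname{Re}\rho>-1/4$. Taking the constant term at $\rho=0$ gives
\[
\chi_T(v,\mu)+\tfrac12\gamma_T(v,\mu)=(-1)^{n+1}\,\frac{\deg M}2\,e_T(v).\qedhere
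\]
\end{proof}

\end{document}
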